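\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mdframed}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newcommand{\tO}{\tilde O}
\newcommand{\eps}{\epsilon}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\polylog}{\mathrm{polylog}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\SQ}{\mathrm{SQ}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\cL}{\mathcal L}
\newcommand{\ip}[1]{\langle #1\rangle}

\title{Near-Optimal Distributed Shortest Paths\\ on Every Weighted Network}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Shortcut-based CONGEST algorithms for single source shortest paths (SSSP) adapt to the topology of the network, but their guarantees ignore the edge weights. Even a universally optimal algorithm is only compared with the hardest weighting of the given topology, which can be polynomially harder than the weighting at hand.

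We give an algorithm that adapts to both. Its running time depends on the \emph{metric shortcut quality} $Q_{G,w}$, which asks for shortcuts only for parts that are well separated in the weighted metric. This parameter never exceeds the usual shortcut quality, and it can be smaller by a factor of $\tilde\Omega(\sqrt n)$. We prove the following.
\begin{itemize}
\item A $(1+\eps)$-approximate shortest path tree, or a forest from any source set, can be computed in $\tO((Q_{G,w}+n^{o(1)})/\eps)$ rounds with no knowledge of the network. If the topology is known and the weights are not, $\tO(Q_{G,w}/\eps)$ rounds suffice.
\item On every weighted network, approximating the distance to a source set within a polylogarithmic factor takes $\tilde\Omega(Q_{G,w})$ rounds, even if the topology \emph{and all the weights} are known in advance.
\end{itemize}
The upper bounds extend to transshipment and to distance labels.
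\end{abstract}

\section{Introduction}

This paper determines how many rounds it takes to approximate shortest paths from a set of sources, separately for every weighted network.

Haeupler and Li~\cite{HL} showed that shortest paths can be approximated in time close to the shortcut quality $Q_G$ of the topology $G$. Their main theorem gives a tree of stretch $L^{O(\log\log n)/\log(1/\beta)}$ in $\tO(Q_G/\beta)$ rounds, where $L$ is the weighted diameter and $\tO$ hides factors polylogarithmic in $n$. Later work reduced the stretch to $1+\eps$~\cite{ZGYHS,RGHZL} and proved that shortcut quality is a lower bound on every topology~\cite{HWZ}.

That lower bound, however, lets an adversary choose the weights. It says nothing about a given weighted network. We show that a smaller parameter, which depends on the weights, governs the problem. As a consequence, an algorithm that starts with no knowledge is almost as fast as the best algorithm whose nodes already store all pairwise distances.

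Section~\ref{sec:summary} defines the parameter, Section~\ref{sec:model} defines the problems, and Sections~\ref{sec:results} and~\ref{sec:related} give the results and earlier work. The algorithms are in Sections~\ref{sec:covers} and~\ref{sec:solve}, and the lower bound is in Section~\ref{sec:lower}. Two subroutines are proved in the appendices.

\subsection{Shortcuts and Separated Partitions: A Brief Summary}\label{sec:summary}

\begin{defn}[Shortcuts \cite{GH}]
A \textbf{valid partition} of $G=(V,E)$ is a family of disjoint connected node sets $U_1,U_2,\dots$, called parts, which need not cover $V$. A \textbf{shortcut} gives each part an edge set $E_i\subseteq E$. Its dilation is the largest hop-diameter of a graph $G[U_i]+E_i$. Its congestion is the largest number of sets $E_i$ that contain one edge. Its \textbf{quality} is the sum of the two.
\end{defn}

Let $\SQ_G$ be the least $q$ such that every valid partition has a shortcut of quality at most $q$. The parameter $Q_G$ of~\cite{HL} allows only shortcuts inside a shallow spanning tree, so $\SQ_G\le Q_G$. We restrict the partitions instead. Let $d$ be the distance under the edge weights $w$, and fix $\tau:=\lceil 50\ln n\rceil$.

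\begin{defn}[Metric shortcut quality]
A valid partition is \textbf{$r$-separated} if different parts are at distance at least $r$ and every $G[U_i]$ has weighted diameter at most $\tau r$. We let $Q_{G,w}$ be the least $q$ such that, for all $r>0$, every $r$-separated partition has a shortcut of quality at most $q$.
\end{defn}

The partition $\{V\}$ is $r$-separated for large $r$. Hence, if $D$ is the hop-diameter of $G$,
\[ D\le Q_{G,w}\le \SQ_G\le Q_G. \]

\subsection{CONGEST Model and Shortest Path Problems}\label{sec:model}

\subsubsection{CONGEST Model}

The network is a connected undirected graph with $n\ge2$ nodes, unique $O(\log n)$-bit IDs, and integer weights in $[1,\poly(n)]$. In a synchronous round, every edge carries $O(\log n)$ bits in each direction. Local computation is free. A node initially knows its own input and the weights of its edges. We say that \emph{the topology is known} if the nodes also know $G$, but not $w$. A BFS tree, $n$, and an estimate of $D$ are available after $O(D)$ rounds. ``W.h.p.'' means with probability $1-n^{-C}$ for any chosen constant $C$.

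\subsubsection{Shortest Path Problems}

The input is a source set $S\subseteq V$, and every node knows whether it belongs to $S$.

\begin{defn}
In the \textbf{$\alpha$-approximate distance problem}, every node $v$ outputs a number in $[d(v,S),\alpha\, d(v,S)]$, where $d(v,\emptyset)=\infty$. In the \textbf{$\alpha$-approximate forest problem}, $S$ is nonempty, and every $v\notin S$ also outputs a neighbor as its parent. The parents must lead from $v$ to $S$ along a path whose weight is at most the number output by $v$. The case $|S|=1$ is the \textbf{SSSP tree problem}.
\end{defn}

\begin{defn}
$\OPT_\alpha(G,w)$ is the least number of rounds in which an algorithm designed for $(G,w)$ solves the $\alpha$-approximate distance problem. Its nodes know $G$ and $w$ and share randomness. For every $S$ and $v$, the output of $v$ must be correct with probability at least $2/3$.
\end{defn}

This benchmark has to range over source sets. With a single source, fully informed nodes finish in $D$ rounds by flooding its ID, while uninformed nodes need $\tilde\Omega(\sqrt n)$ rounds on some networks with $D=O(\log n)$~\cite{DS}.

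\subsection{Our Results}\label{sec:results}

\subsubsection{SSSP}

\begin{theorem}\label{thm:main}
Let $\eps\in(0,1]$ and let $k\ge1$ be an integer. There is a distributed algorithm that, w.h.p., solves the $(1+\eps)$-approximate forest problem, and hence the SSSP tree problem, in
\[ 2^{O(k)}\cdot\tO\big((Q_{G,w}+n^{1/k})/\eps\big) \]
rounds. If the topology is known, $\tO(Q_{G,w}/\eps)$ rounds suffice.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every weighted network and every $\alpha\ge1$, $\;Q_{G,w}=O(\alpha\log^5n)\cdot\OPT_\alpha(G,w)$.
\end{theorem}

The choices $k=\lceil\log\log n\rceil$ and $k=\lceil\sqrt{\log n}\rceil$ give the first corollary below.

\begin{corollary}
For every $\alpha\ge1$, the $(1+\eps)$-approximate forest problem can be solved, w.h.p.\ and with no knowledge of the network, within each of the bounds
\[ \tO\big((\alpha\,\OPT_\alpha(G,w)+n^{1/\log\log n})/\eps\big)
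\qquad\text{and}\qquad
\alpha\,\OPT_\alpha(G,w)\cdot2^{O(\sqrt{\log n})}/\eps . \]
\end{corollary}

\begin{corollary}
$\OPT_\alpha(G,w)=\tilde\Theta(Q_{G,w})$ whenever $1+1/\polylog(n)\le\alpha\le\polylog(n)$. One algorithm that knows only the topology attains this bound for all weightings.
\end{corollary}

The gain can be polynomial, both over shortcut quality and over the hop-length of shortest paths. Take the standard hard topology~\cite{DS}: $m$ paths with $m$ nodes each, and a balanced binary tree whose $j$th leaf is adjacent to the $j$th node of every path. Here $\SQ_G=\tilde\Omega(\sqrt n)$~\cite{GH}. Give the tree edges weight $n$ and all other edges weight $1$. Call a leaf together with its neighbors on the paths a column. Every near-shortest path from the first column to the last has $\Omega(\sqrt n)$ hops.

On the other hand, distinct nodes of columns $j$ and $j'$ are at distance $\Theta(|j-j'|+1)$, and all distances from an inner tree node to other nodes lie between $n$ and $O(n\log n)$. Two passes over the tree tell each column the nearest column that has a source. So $\OPT_{O(\log n)}=O(\log n)$, and $Q_{G,w}=\polylog(n)$ by Theorem~\ref{thm:lower}. Our algorithm takes $n^{o(1)}/\eps$ rounds on this network.

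\subsubsection{Distance labeling schemes}

\begin{theorem}\label{thm:labels}
In the time of Theorem~\ref{thm:main} with $\eps=1$, w.h.p.\ every node can compute a label of $O(\log^3n)$ bits such that any two labels determine the distance of their nodes within a factor $O(\log^2n)$.
\end{theorem}

\subsubsection{Transshipment problem}

A flow $f\ge0$ on the arcs (directed edges) \emph{routes} $b\in\mathbb R^V$ if the net outflow at every $v\in V$ is $b_v$. Its cost is $\cost(f)=\sum_af_aw(a)$.

\begin{theorem}\label{thm:ts}
Let $b$ be a polynomially bounded integer demand that sums to zero. In the time of Theorem~\ref{thm:main}, w.h.p.\ one can route $b$ at $1+\eps$ times the minimum cost.
\end{theorem}

\subsection{Related Work}\label{sec:related}

Becker et al.~\cite{BFKL} compute $(1+\eps)$-approximate shortest paths in $\tO(\sqrt n+D)\poly(1/\eps)$ rounds by solving transshipment problems; see also~\cite{Sh1,Li}. Zuzic et al.~\cite{ZGYHS} need only $n^{o(1)}/\eps^2$ aggregations over valid partitions. Rozho\v n et al.~\cite{RGHZL} reduce the overhead to $\tO(1/\eps^2)$. Grunau, Kyng and Zuzic~\cite{GKZ} obtain the dependence $1/\eps$ for transshipment. One aggregation takes $\tO(\SQ_G)$ rounds if the topology is known~\cite{HWZ}, and $\poly(\SQ_G)\,n^{o(1)}$ rounds otherwise~\cite{HRG}. To our knowledge, no earlier algorithm is competitive on every weighted network.

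The SSSP algorithms of~\cite{ZGYHS,RGHZL} round a flow to a tree and then aggregate along that tree. The tree may contain many long paths that are close together, as in the example above, so its subtrees are not separated. Our main technical contribution is to avoid rounding. We extract a distance bound for every node from the fractional flow (Lemma~\ref{lem:upper}), and we recover the tree from distances alone (Section~\ref{sec:tree}).

We use several known ideas. The scale-by-scale construction and the routing in Lemma~\ref{lem:frame} follow~\cite{RGHZL,GKZ}, and the clusters come from random shifts~\cite{MPX}. Lemma~\ref{lem:upper} is related to partial symmetrization~\cite{KMP} and multilevel preconditioning~\cite{BPX}. The lower bound uses moving cuts~\cite{DS,HWZ}; the new points are that the hard input is encoded in $S$ alone and that the cut has many sides. The appendices combine Sherman's regularizer~\cite{Sh2}, the short-flow method of Emdin, Guerraoui and Paramonov~\cite{EGP}, cut-matching games~\cite{KKOV,HHG}, and hierarchical expander routing~\cite{GKS,GL}.

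\section{Separated Covers}\label{sec:covers}

Put $\lambda:=2\tau$ and $r_i:=\lambda^i$. Fix $\ell_{\max}=O(\log n)$ such that $r_{\ell_{\max}}$ exceeds the weighted diameter. We cluster the network at the scales $r_0,\dots,r_{\ell_{\max}}$, in this order.

\begin{defn}\label{def:layer}
An \textbf{$r$-layer} consists of sets $C_c\subseteq P_c\subseteq U_c$, indexed by $O(\log n)$-bit names $c$, and a function $\pi:V\to[0,1]$, such that:
\begin{enumerate}
\item The sets $U_c$ form an $r$-separated partition.
\item Each \textbf{cluster} $C_c$ lies in one connected component of $G[P_c]$.
\item $\pi$ is $(1/r)$-Lipschitz with respect to $d$, and is positive exactly on the clusters.
\item Every node $v$ knows $\pi(v)$, and it knows $c$ if $v\in P_c$. The sets $U_c$ need not be known.
\end{enumerate}
An \textbf{$r$-cover} is a list of at most $J=O(\log n)$ such layers in which every node has $\pi(v)=1$ at least once.
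\end{defn}

If $\pi(v)=1$, then the cluster of $v$ contains all nodes at distance less than $r$ from $v$. The singletons with $\pi\equiv1$ form an $r_0$-cover. Appendix~\ref{app:agg} proves the following.

\begin{lemma}\label{lem:agg}
All clusters of a layer can compute a sum or minimum of values held by their nodes in $2^{O(k)}\tO(Q_{G,w}+n^{1/k})$ rounds, w.h.p. If the topology is known, $\tO(Q_{G,w})$ rounds suffice.
\end{lemma}

A \emph{step} is one such aggregation, one aggregation over the BFS tree, or one ordinary round. We will solve the forest problem in $\tO(1/\eps)$ steps. We assume $\eps\ge1/n$, since otherwise Bellman--Ford is fast enough. All accuracy parameters are therefore at least $1/\poly(n)$.\footnote{Numbers are sent with $O(\log n)$ bits of precision. Distinct nodes are at distance at least $1$, so this changes Lipschitz constants by $1/\poly(n)$, which rescaling undoes. We round the distributions $\nu_i(v,\cdot)$ below so that they still sum to $1$, and we round a flow before computing its residual demand. Flow conservation is then exact.}

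The main subroutine assumes covers at the scales $r_0,\dots,r_\ell$. Let $R:=r_{\ell+2}$. Given $p:V\to[0,R]$, the subroutine approximates the \emph{envelope}
\[ p^*(v):=\min_{u\in V}\big(p(u)+d(u,v)\big). \]

It works in an auxiliary graph $H$. Start from $G$, add a node $\sigma$, and join each $v$ to $\sigma$ by an edge of weight $R+p(v)$. Regard $\{\sigma\}$ as the only cluster of scale $\ell+1$, and let the \emph{leader} of a cluster be its node of least ID. For $i\le \ell$, a cluster $C$ of scale $i$ and a cluster $C'$ of scale $i+1$ form a \emph{link} $e=(C,C')$ if they intersect or if $i=\ell$. For each link, add an edge of weight $w(e):=2r_{i+2}$ between the two leaders. For $i<\ell$ this weight is at least twice the distance of the leaders, and for $i=\ell$ it is $2R$. So the distance from $v$ to $\sigma$ in $H$ is
\[ h(v)=R+p^*(v). \]
All functions on $V$ are extended by $0$ at $\sigma$, and flows need not be conserved at $\sigma$.

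For a cluster $C$ of scale $i$ that contains $v$, let $\nu_i(v,C)$ be the value $\pi(v)$ in the layer of $C$, divided by the sum of the values $\pi(v)$ over all layers of that scale. Put $\nu_i(v,C):=0$ if $v\notin C$, except that $\nu_{\ell+1}(v,\{\sigma\}):=1$. For a link $e=(C,C')$ from scale $i$ and a function $\phi$, define
\[ N_e(v):=\nu_i(v,C)\,\nu_{i+1}(v,C'),\qquad
\nabla_e\phi:=\phi(\text{leader of }C)-\phi(\text{leader of }C'). \]

\begin{lemma}\label{lem:frame}
Let $\kappa:=8J\lambda^2(\ell+1)=\polylog(n)$.
\begin{enumerate}
\item[(a)] $\sum_eN_e(v)=\ell+1$ for all $v\in V$.
\item[(b)] $\phi=\sum_e(\nabla_e\phi)N_e$ for every function $\phi$.
\item[(c)] $\sum_ew(e)|N_e(u)-N_e(v)|\le\kappa\, w(a)$ for every edge $a=uv$ of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $\nu_i(v,\cdot)$ is a probability distribution, which gives (a). Let $\phi_i(v)$ be the mean of $\phi$ at the leader of a cluster drawn from $\nu_i(v,\cdot)$. The links from scale $i$ contribute $\phi_i(v)-\phi_{i+1}(v)$ to the sum in (b). The sum telescopes, with $\phi_0=\phi$ and $\phi_{\ell+1}=0$.

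For (c), first let $u,v\in V$. We claim that $\|\nu_i(u,\cdot)-\nu_i(v,\cdot)\|_1\le2Jd(u,v)/r_i$. This is trivial if $d(u,v)\ge r_i$. Otherwise no layer has $u$ and $v$ in different clusters, so the vectors differ by at most $Jd(u,v)/r_i$ before normalization. Their norms are at least $1$, so normalizing at most doubles the difference. The links from scale $i$ therefore contribute at most $2r_{i+2}\cdot4Jd(u,v)/r_i\le8J\lambda^2w(a)$. If $v=\sigma$, then the sum is $\sum_{i\le\ell}2r_{i+2}\le4R$, and $w(a)\ge R$.
\end{proof}

\paragraph{Communicating in $H$.}
A cluster of scale $i$ has diameter less than $r_{i+1}$, so it meets at most one cluster in each layer of the next scale. We simulate each link at a node of $C\cap C'$, or of $C$ if $C'=\{\sigma\}$. In $\tO(1)$ steps, every edge of $H$ can then read $\tO(1)$ numbers from its endpoints, and every node can learn $\tO(1)$ sums of numbers supplied by its edges. Also, $N_e$ is supported in $C$, and only $\tO(1)$ of the functions $N_e$ are nonzero at any node. So $\tO(1)$ steps suffice to evaluate $\sum_ey_eN_e$ at all nodes, or to evaluate $\ip{N_e,b}$ and
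\[ \Lambda_e(f):=\sum_{a=(u,v)}f_a\,|N_e(u)-N_e(v)| \]
for all links. For the last sum, an arc hands each nonzero term to an endpoint at which $N_e\ne0$.

\begin{mdframed}
\textbf{Algorithm} $\mathtt{Envelope}(\ell,p,\delta)$, for $\delta\in(0,1]$
\begin{enumerate}
\item Set $X:=V$ and $\eta:=\delta r_\ell/(24R)$.
\item While $X\neq\emptyset$:
\begin{enumerate}
\item Compute a flow $f$ routing $\mathbf 1_X$ and a potential $\phi\le h$ (Lemma~\ref{lem:flow}).
\item From $f$, compute upper bounds $u\ge h$ (Lemma~\ref{lem:upper}).
\item Remove from $X$ every $x$ with $u(x)-\phi(x)\le\delta r_\ell$.
\end{enumerate}
\item Output the pointwise maximum of the potentials $\phi$, minus $R$.
\end{enumerate}
\end{mdframed}

\subsection{Correctness}

We need a solver for bilinear games, which is proved in Appendix~\ref{app:game}.

\begin{lemma}\label{lem:game}
Let $A$ be a matrix whose columns have $\ell_1$-norm at most $1$. Let $\|c\|_\infty\le1$, let $\mathcal X=\prod_j[0,M_j]$ with $M_j\ge1$, and put $L(x,y):=\ip{c,x}+\ip{y,Ax-g}$. Suppose that the dimensions, the $M_j$, $\|g\|_1$ and $T$ are at most $\poly(n)$. With $O(T\log n)$ coordinatewise operations and products with $A$, $|A|$ and their transposes, one can compute $\bar x\in\mathcal X$ and $\bar y$ with $\|\bar y\|_\infty\le1$ such that, for all $x\in\mathcal X$,
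\[ \ip{c,\bar x}+\|A\bar x-g\|_1\le L(x,\bar y)+O\Big(\frac{\log n}{T}\Big)\big(\|x\|_1+\|g\|_1+1\big). \]
Here $|A|$ is the entrywise absolute value of $A$.
\end{lemma}

The next lemma is accelerated transshipment, as in~\cite{GKZ}.

\begin{lemma}\label{lem:flow}
Let $\eta\in(0,1]$, and suppose that the minimum cost $\opt$ of routing $b$ in $H$ lies in $[1,\poly(n)]$. In $\tO(1/\eta)$ steps we can compute a flow $f$ in $H$ that routes $b$ and a function $\phi$ that is $1$-Lipschitz on $H$, with $\cost(f)\le(1+\eta)\ip{b,\phi}$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:game} with a row for each link $e$, a column for each arc $a=(u,v)$ of $H$, and
\[ A_{e,a}=\frac{w(e)(N_e(u)-N_e(v))}{\kappa\,w(a)},\qquad
g_e=\frac{w(e)\ip{N_e,b}}{\kappa},\qquad c_a=\frac1\kappa . \]
By Lemma~\ref{lem:frame}(c) the columns have norm at most $1$. An optimal flow $f^*$ gives $g=Ax$ with $x_a=f^*_aw(a)$, so $\|g\|_1\le\opt$. Let $\eta':=\eta/8$, and let all caps equal some $M=\poly(n)$ with $M\ge(\kappa+2)\opt/\eta'$.

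Send $\bar x_a/w(a)$ along each arc $a$, and let $b'$ be the demand that remains. Then send the signed amount $\ip{N_e,b'}$ along each link $e$. By Lemma~\ref{lem:frame}(b) this routes $b'$, at cost $\kappa\|A\bar x-g\|_1$. Let $f$ be the combined flow, and let $\phi_0:=-\sum_e\bar y_ew(e)N_e$. For $T=O(\kappa\log n/\eta)$, the guarantee multiplied by $\kappa$ reads
\[ \cost(f)\le\ip{b,\phi_0}+\sum_{a=(u,v)}x_a\Big(1-\frac{\phi_0(u)-\phi_0(v)}{w(a)}\Big)+\eta'\big(\|x\|_1+2\opt\big). \]
The choice $x=0$ gives $(1-2\eta')\cost(f)\le\ip{b,\phi_0}$. Next put $M$ on a single arc. Since $\cost(f)\ge0$ and $\ip{b,\phi_0}\le\kappa\|g\|_1\le\kappa\,\opt$, we get $\phi_0(u)-\phi_0(v)\le(1+2\eta')w(a)$. So $\phi:=\phi_0/(1+2\eta')$ works.
\end{proof}

For $b=\mathbf 1_X$, this potential is close to $h$ on most of $X$, but we do not know where. To find out, we compute the expected length of a random walk that follows the flow. This is a nonsymmetric linear system. A cheap circulation on the links makes it well conditioned in the coordinates $N_e$.

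\begin{lemma}\label{lem:upper}
Let $f$ route $\mathbf 1_X$ in $H$, where $X\ne\emptyset$ and $\cost(f)\le\poly(n)$. In $\tO(1/\eta)$ steps we can compute a function $u\ge h$ with $\sum_{x\in X}u(x)\le(1+\eta)\cost(f)$.
\end{lemma}

\begin{proof}
\emph{Adding a circulation.}
Let $\mu:=\eta/(8\kappa)$, and let $\zeta=1/\poly(n)$ be small. For a vector $t\ge0$ on the links, let $f+t$ be the flow $f$ with $t_e$ added to both directions of each link $e$. It still routes $\mathbf 1_X$. Iterate the map $t\mapsto\zeta\mathbf 1+\mu\Lambda(f+t)$ from $t=0$. By Lemma~\ref{lem:frame}(c), it contracts the norm $\sum_ew(e)|t_e|$ by the factor $2\mu\kappa\le1/2$. After $O(\log n)$ iterations, the next iterate differs by at most $\zeta$ in every coordinate. Thus
\[ t_e\ge\max\{\zeta,\ \mu\Lambda_e(f+t)\},\qquad
\sum_ew(e)t_e\le2\mu\kappa\,\cost(f)+2\zeta\sum_ew(e). \]
The flow $f':=f+t$ therefore has cost at most $(1+2\eta/3)\cost(f)$.

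\emph{The linear system.}
For $v\in V$, define
\[ (\cL\phi)(v):=\sum_{a=(v,v')}f'_a\big(\phi(v)-\phi(v')\big),\qquad \gamma(v):=\sum_{a=(v,v')}f'_aw(a). \]
Flow conservation says that $\sum_{a=(v,v')}f'_a(\chi(v)-\chi(v'))=\sum_X\chi$ for every function $\chi$, where the sum is now over all arcs. Applying this to $\chi=\psi\phi$ gives two expressions for the same form:
\begin{equation}\label{eq:form}
\ip{\psi,\cL\phi}=\sum_{a}f'_a\,\psi(v)\big(\phi(v)-\phi(v')\big)
=\sum_X\psi\phi+\sum_{a}f'_a\,\phi(v')\big(\psi(v')-\psi(v)\big).
\end{equation}
Averaging them with $\psi=\phi$ yields
\begin{equation}\label{eq:coercive}
\ip{\phi,\cL\phi}\ge\tfrac12\sum_af'_a\big(\phi(v)-\phi(v')\big)^2\ge\sum_et_e(\nabla_e\phi)^2 .
\end{equation}
By Lemma~\ref{lem:frame}(b), $\cL$ is invertible. Let $u^*:=\cL^{-1}\gamma$.

Since $h$ is $1$-Lipschitz, $\cL(u^*-h)\ge0$. So $u^*-h$ is at each node at least a weighted average of its values at the out-neighbors. A negative minimum would spread along the links to $\sigma$, where the value is $0$. Hence $u^*\ge h$. Now apply conservation to $\chi=u^*$. The arcs that leave $\sigma$ contribute at most $0$, so $\sum_Xu^*\le\sum_v\gamma(v)\le\cost(f')$. It remains to compute $u^*$ within $1/\poly(n)$ and to round it up.

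\emph{Conditioning.}
Let $P_{e,v}:=\sqrt{\mu/t_e}\,N_e(v)$ and $B:=P\cL P^{\top}$. Put $K_{e,e'}:=|\ip{N_e,\cL N_{e'}}|$. The first expression in~\eqref{eq:form} and Lemma~\ref{lem:frame}(a) give $\sum_eK_{e,e'}\le(\ell+1)\Lambda_{e'}(f')$. Conservation gives $\sum_XN_e\le\Lambda_e(f')$, so the second expression gives $\sum_{e'}K_{e,e'}\le2(\ell+1)\Lambda_e(f')$. Since $\Lambda_e(f')\le t_e/\mu$, Cauchy--Schwarz shows that
\[ |\ip{z,Bz'}|\le\Big(\sum_{e,e'}K_{e,e'}\frac{\mu z_e^2}{t_e}\Big)^{1/2}\Big(\sum_{e,e'}K_{e,e'}\frac{\mu z_{e'}'^{\,2}}{t_{e'}}\Big)^{1/2}\le2(\ell+1)\|z\|_2\|z'\|_2 . \]
Next let $z$ lie in the range of $P$, and put $\phi:=P^\top z$. Then $z$ is the shortest vector that $P^\top$ maps to $\phi$. By Lemma~\ref{lem:frame}(b), $P^\top$ also maps $(\sqrt{t_e/\mu}\,\nabla_e\phi)_e$ to $\phi$. So~\eqref{eq:coercive} gives $\ip{z,Bz}\ge\mu\|z\|_2^2$.

\emph{Solving the system.}
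The equation $Bz=P\gamma$ thus has a solution $z^*$ in the range of $P$, of norm at most $\poly(n)$. By Lemma~\ref{lem:frame}(b), $P$ is injective, so $u^*=P^\top z^*$. Divide the equation by $4(\ell+1)$ and write it as $\bar Bz=\bar g$. Then $\|\bar B\|\le1/2$, and $\mu$ becomes $\bar\mu:=\mu/(4\ell+4)$. Starting from $z=0$, repeat the extragradient step~\cite{Kor}
\[ z':=z-(\bar Bz-\bar g),\qquad z'':=z-(\bar Bz'-\bar g), \]
and continue from $z''$. The differences $\xi,\xi',\xi''$ between these vectors and $z^*$ lie in the range of $P$. They satisfy $\xi-\xi'=\bar B\xi$, and hence $\|\xi'\|\ge\|\xi\|/2$. Therefore
\[ \|\xi''\|^2=\|\xi\|^2-2\ip{\xi',\bar B\xi'}+\|\bar B(\xi-\xi')\|^2-\|\xi-\xi'\|^2\le(1-\bar\mu/2)\|\xi\|^2 . \]
After $O(\log n/\bar\mu)=\tO(1/\eta)$ iterations of $\tO(1)$ steps each, the error is $1/\poly(n)$. Rounding errors orthogonal to the range of $P$ have no effect, because $P^\top$ annihilates them.
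\end{proof}

\begin{lemma}\label{lem:env}
$\mathtt{Envelope}(\ell,p,\delta)$ takes $\tO(1/\delta)$ steps. It outputs a $1$-Lipschitz function that lies between $p^*-\delta r_\ell$ and $p^*$.
\end{lemma}

\begin{proof}
Each $\phi$ is $1$-Lipschitz and vanishes at $\sigma$, so $\phi\le h\le u$. A maximum of $1$-Lipschitz functions is $1$-Lipschitz. The removal rule now gives the stated accuracy. Since $h\le2R$,
\[ \sum_X(u-\phi)\le\big((1+\eta)^2-1\big)\sum_X\phi\le6\eta R|X|=\delta r_\ell|X|/4 . \]
All terms are nonnegative, so each iteration removes at least three quarters of $X$.
\end{proof}

\subsection{Algorithm Main Loop}

Given covers up to scale $r_\ell$, we build $J=O(\log n)$ independent layers at scale $r:=r_{\ell+1}$. We use random shifts~\cite{MPX}, and each node reads the ID of its center from distances, one bit at a time.

\begin{mdframed}
\textbf{Algorithm} $\mathtt{Layer}(\ell)$
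\begin{enumerate}
\item Each node $u$ draws an exponential variable $Z_u$ of mean $7r$, and sets $p(u):=\max\{0,\tau r/2-Z_u\}$.
\item For each bit position $j$ and each $b\in\{0,1\}$, let $p_{j,b}(u):=p(u)$ if bit $j$ of the ID of $u$ is $b$, and $p_{j,b}(u):=R$ otherwise. Compute $\phi_{j,b}:=\mathtt{Envelope}(\ell,p_{j,b},1)$.
\item Set $m(v):=\min_j|\phi_{j,0}(v)-\phi_{j,1}(v)|$. If $m(v)\ge2r$, then $v$ joins $P_c$, where bit $j$ of $c$ is the $b$ with the smaller value $\phi_{j,b}(v)$.
\item Let $\pi(v)$ be $(m(v)-4r)/(2r)$, clipped to $[0,1]$, and let $C_c:=\{v\in P_c:\pi(v)>0\}$.
\end{enumerate}
\end{mdframed}

\begin{lemma}\label{lem:covers}
W.h.p., covers at all scales are computed in $\tO(1)$ steps.
\end{lemma}

\begin{proof}
Let $\theta_u(v):=p(u)+d(u,v)$. Let $c(v)$ minimize $\theta_u(v)$ over $u$, and let $\gap(v)$ be the difference between the two smallest values. Define $U_c:=\{v:c(v)=c,\ \gap(v)\ge r\}$.

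Along a shortest path from $v$ to $c(v)$, the minimizer stays the same and the gap does not decrease. This path has weight at most $p(v)\le\tau r/2$. So $G[U_c]$ is connected and has weighted diameter at most $\tau r$. The $2$-Lipschitz function $\theta_{c'}-\theta_c$ is at least $r$ on $U_c$ and at most $-r$ on $U_{c'}$. Hence the sets $U_c$ are $r$-separated.

The value $p_{j,b}^*(v)$ is the minimum of $R$ and all $\theta_u(v)$ for which bit $j$ of $u$ is $b$. Also $R-\theta_{c(v)}(v)\ge10r$, and the envelopes have one-sided error at most $r$. Therefore
\[ \min\{\gap(v),10r\}-r\le m(v)\le\gap(v)+r . \]
If $m(v)\ge2r$, then all comparisons in step~3 are correct and $\gap(v)\ge r$. Thus $P_c\subseteq U_c$. If $v\in C_c$, then $\gap(v)>3r$, so $m\ge2r$ on a shortest path from $v$ to $c$. This path lies in $P_c$, which gives property~2 of Definition~\ref{def:layer}. Property~3 holds because $m$ is $2$-Lipschitz.

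Finally, $\pi(v)=1$ whenever $\gap(v)\ge7r$. Without the truncation in step~1, this event has probability at least $1/e$, by memorylessness~\cite{MPX}. The truncation has an effect with probability at most $ne^{-\tau/14}\le1/4$. So $O(\log n)$ layers form a cover w.h.p.
\end{proof}

\section{Solving SSSP and Related Problems}\label{sec:solve}

\subsection{SSSP Trees}\label{sec:tree}

We first turn envelopes into a Bellman--Ford step of long range.

\begin{lemma}\label{lem:relax}
Let $r=r_\ell$, $\delta\le1/4$ and $\psi:V\to[0,\poly(n)]\cup\{\infty\}$. In $\tO(1/\delta)$ steps, each node $v$ can compute a value $o(v)$ such that
\begin{enumerate}
\item[(a)] $o(v)\ge\psi(u)+d(u,v)$ for some $u$ with $d(u,v)\le\tau r$, and
\item[(b)] $o(v)\le\psi(u)+d(u,v)+\delta r$ for every $u$ with $d(u,v)\le r/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each node takes the least of the following offers, over all layers of the $r$-cover. Every cluster $C$ computes $m_C:=\min_C\psi$ and offers $m_C+\tau r$ to its nodes. Then, for $j=0,\dots,4\tau$, each $u\in C$ sets $p(u):=\psi(u)-m_C-jr/4$ if this is a number in $[0,r/4]$. All other nodes set $p(u):=R$. Let $\phi:=\mathtt{Envelope}(\ell,p,\delta)$. A node $v\in C$ with $\phi(v)+\delta r<r$ gets the offer $m_C+jr/4+\phi(v)+\delta r$.

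Offers of the first kind satisfy (a). For the second kind, $p^*(v)<r$. So the minimizer is a clustered node at distance less than $r$ from $v$. It lies in $C$, and (a) follows.

For (b), take a layer with $\pi(v)=1$, so that $u$ and $v$ share a cluster $C$. If $\psi(u)\ge m_C+\tau r$, the first offer suffices. Otherwise $p(u)\le r/4$ for some $j$. Then $p^*(v)\le r/2$, and the offer for this $j$ satisfies (b).
\end{proof}

We apply these steps from the largest scale to the smallest, and we charge slightly more at larger scales. Every long jump is then undercut by shorter ones, until only real edges are left.

\begin{mdframed}
\textbf{Algorithm} $\mathtt{Forest}(S,\eps)$
\begin{enumerate}
\item Compute the covers. Set $\delta:=\eps/(15\ell_{\max})$ and $s_\ell:=1+12\ell\delta$. Set $\psi:=0$ on $S$ and $\psi:=\infty$ elsewhere.
\item For each phase $\ell=\ell_{\max},\dots,0$, repeat $1+4\tau\lambda$ times:
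\begin{enumerate}
\item If $\ell\ge1$, apply Lemma~\ref{lem:relax} to $\psi/s_\ell$. If $s_\ell\,o(v)+\delta r_\ell<\psi(v)$, lower $\psi(v)$ to this value. Call this a \emph{jump}.
\item If some neighbor $u$ has $\psi(u)+w(uv)<\psi(v)$, lower $\psi(v)$ to the least such value, and make that neighbor the parent of $v$.
\end{enumerate}
\item Output $\psi$ and the parents.
\end{enumerate}
\end{mdframed}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The algorithm takes $\tO(1/\eps)$ steps, so Lemma~\ref{lem:agg} gives the running time.

Let $\psi$ and $\psi'$ be the values before and after phase $\ell$, and let $d(u,v)\le\tau r_{\ell+1}$. Split a shortest path from $u$ to $v$ greedily into pieces. A piece is a maximal subpath of weight at most $r_\ell/4$, followed by one more edge if the path continues. There are at most $1+4d(u,v)/r_\ell\le1+4\tau\lambda$ pieces. By Lemma~\ref{lem:relax}(b), one iteration advances over one piece, and charges at most $s_\ell$ times its weight plus $3\delta r_\ell$. In phase $0$ the pieces are single edges, so no jump is needed. Hence
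\begin{equation}\label{eq:phase}
\psi'(v)\le\psi(u)+s_{\ell+1}\,d(u,v)+3\delta r_\ell .
\end{equation}

Suppose that the last change of $\psi(v)$ before phase $\ell$ was a jump in phase $\ell+1$. Values only decrease, so Lemma~\ref{lem:relax}(a) gives a node $u$ with $d(u,v)\le\tau r_{\ell+1}$ and
\[ \psi(v)\ge\psi(u)+s_{\ell+1}\,d(u,v)+\delta r_{\ell+1}. \]
Since $3r_\ell<r_{\ell+1}$, inequality~\eqref{eq:phase} shows that $\psi(v)$ changes again. So the final change at a node is never a jump. At the end, every $v\notin S$ with a finite value has a parent $u$ with $\psi(u)+w(uv)\le\psi(v)$. The parents therefore lead to $S$ along a path of weight at most $\psi(v)$.

Finally, for $v\notin S$ choose $\ell$ with $r_\ell\le d(v,S)<r_{\ell+1}$. Applying~\eqref{eq:phase} to the nearest source gives $\psi(v)\le(s_{\ell+1}+3\delta)\,d(v,S)\le(1+\eps)\,d(v,S)$.
\end{proof}

\subsection{Distance Labeling Schemes}

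\begin{proof}[Proof of Theorem~\ref{thm:labels}]
The label of a node lists the name of its cluster, if any, in each of the $O(\log^2n)$ layers. For $u\ne v$, let $i\ge1$ be the least scale at which they share a cluster. It exists because $r_{\ell_{\max}}>d(u,v)$. Then $r_{i-1}\le d(u,v)\le\tau r_i=2\tau^2r_{i-1}$.
\end{proof}

\subsection{Transshipment Problem}

\begin{proof}[Proof of Theorem~\ref{thm:ts}]
Form $H$ with $\ell=\ell_{\max}$ and $p\equiv0$, and think of $\sigma$ as placed at an arbitrary node. Every added edge weighs at least twice the distance in $G$ between its ends. So $G$ and $H$ have the same optimum $\opt$.

Apply Lemma~\ref{lem:flow} with $\eta:=\eps/10$, and keep the part of $f$ that lies on $G$. Let $Y$ be the cost of the rest. The remaining demand can be routed in $G$ at cost $Y/2$. Hence $\opt\le(1+\eta)\opt-Y/2$, and the remaining demand has optimum at most $\eta\,\opt$. Repeat $O(\log n)$ times, rescaling the demand each time. Route what is left on the BFS tree, which loses only a factor $\poly(n)$ on that part. The total cost is at most $\big(\frac{1+\eta}{1-\eta}+\eta\big)\opt\le(1+\eps)\opt$.
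\end{proof}

\section{A Lower Bound for Every Weighted Network}\label{sec:lower}

Fix an $r$-separated partition $U_1,U_2,\dots$ and an algorithm that runs in $T=\OPT_\alpha(G,w)$ rounds. We have $1\le T\le n$. We may assume $\alpha\le n$, since $Q_{G,w}\le n$.

\begin{lemma}\label{lem:pairs}
There is an $h=O(\alpha T\log^2n)$ with the following property. Take any $K$ nodes of the parts, called terminals, such that no part has exactly one. Then there are $\Omega(K/\log n)$ disjoint pairs of terminals, each inside one part, that can be joined in $G$ by paths of at most $h$ hops with congestion $O(h\log n)$.
\end{lemma}

\begin{proof}
We use padded decompositions~\cite{Bar}. There is an integer $h'=O(T\log n)$ such that every $n$-point metric has a random partition into cells of diameter less than $h'$, in which any given closed ball of radius $T$ lies in one cell with probability at least $1/2$. Let $B:=\lceil2\alpha\tau\rceil$ and $h:=3Bh'$.

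\emph{Choosing the paths.}
An edge used by $j$ paths so far has $z_e:=n^{-3}(1+1/h)^j$ and length $\mu(e):=1+\lfloor z_e\rfloor$. While two unused terminals of one part are at $\mu$-distance at most $h$, join them by a $\mu$-shortest path. Such a path has at most $h$ hops, and its values $z_e$ sum to at most $h$. So the congestion is $O(h\log n)$, and each path increases $\sum_ez_e$ by at most $1$. If we stop with $F$ paths, then
\begin{equation}\label{eq:cap}
\sum_e(\mu(e)-1)\le F .
\end{equation}
We must show that $F=\Omega(K/\log n)$, so assume $F\le K/10$.

\emph{Pairs that are close in $d$ and far in $\mu$.}
At most $F$ parts have exactly one unused terminal. So at least $K-3F$ unused terminals $t$ share their part $U_i$ with another unused terminal. The two are at $\mu$-distance more than $h$, and they are joined by a path in $G[U_i]$ of weight at most $\tau r$. Follow this path from $t$ until the $\mu$-distance from $t$ first reaches $h/3$ or more.

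A node is within $\mu$-distance $h/3$ of at most one unused terminal of its part. So each edge lies on at most two of these prefixes. Discard $t$ if its prefix has an edge with $\mu(e)>1$. By~\eqref{eq:cap}, at least $K-5F\ge K/2$ terminals remain. On each remaining prefix, mark the first nodes at $\mu$-distance $0,h',\dots,Bh'$ from $t$. Some two consecutive marks $a_t,b_t\in U_i$ satisfy
\[ d(a_t,b_t)\le\tau r/B\le r/(2\alpha), \]
and their $\mu$-distance is at least $h'$. For distinct $t,t'$ in one part, the nodes $a_t$ and $a_{t'}$ are also at $\mu$-distance at least $h/3\ge h'$.

\emph{The hard input.}
Take a padded decomposition of the metric $\mu$, and let a fair coin make each cell a sender or a receiver. Keep $t$ if the ball of $\mu$-radius $T$ around $a_t$ lies in a receiver and $b_t$ lies in a sender. This has probability at least $1/8$. Fix an outcome that keeps at least $K/16$ terminals.

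Give each part $U_i$ an independent uniform bit $\xi_i$. Let $S$ consist of the nodes $b_t$ for the kept terminals $t$ whose part has bit $1$. For a kept $t\in U_i$, we have $d(a_t,S)\le r/(2\alpha)$ if $\xi_i=1$. By separation, $d(a_t,S)\ge r$ if $\xi_i=0$. So the output of $a_t$ reveals $\xi_i$ with probability at least $2/3$.

\emph{Counting information.}
Let $Y$ be a receiver that contains $a_t$ for $k_Y\ge1$ kept terminals. These belong to different parts. Let $\psi(v)$ be the $\mu$-distance from $v$ to $V\setminus Y$, and let $Y_j:=\{v:\psi(v)>j\}$. The set $Y_0=Y$ contains no source, and $Y_T$ contains the $k_Y$ nodes $a_t$.

Fix the algorithm's coins. The states of $Y_j$ after round $j$ are determined by the states of $Y_{j-1}$ after round $j-1$, together with the messages sent in round $j$ from nodes $u\notin Y_{j-1}$ to nodes $v\in Y_j$. Such a message requires $\psi(u)<j<\psi(v)$. On a given edge $e$, this holds for at most $\mu(e)-1$ values of $j$. Let $\Gamma_Y$ be the sum of $\mu(e)-1$ over the edges with an endpoint in $Y$. Then the coins and $O(\Gamma_Y\log n)$ further bits determine all outputs in $Y_T$.

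These outputs predict $k_Y$ independent bits, each with probability at least $2/3$. By Fano's inequality, $k_Y=O(\Gamma_Y\log n)$. Summing over $Y$, and using $\sum_Y\Gamma_Y\le2F$, gives $K/16=O(F\log n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Start with all nodes of all parts as terminals. In each iteration, set aside the parts that have one terminal and apply Lemma~\ref{lem:pairs}. Add each path to the set $E_i$ of its part, and remove one terminal of each pair. After $O(\log^2n)$ iterations every part has a single terminal. Every node of $G[U_i]+E_i$ is within $O(h\log^2n)$ hops of that terminal, and the congestion is $O(h\log^3n)$. So the quality is $O(\alpha T\log^5n)$.
\end{proof}

\section{Conclusion and Future Work}

The metric shortcut quality determines the complexity of approximate distances to a source set on every weighted network, up to polylogarithmic factors. Knowing the weights in advance saves at most such factors. Knowing the topology saves in addition at most an additive $n^{o(1)}$.

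We have not removed this additive term. In an unknown topology, our algorithm is within a polylogarithmic factor of optimal when $Q_{G,w}\ge n^{1/\log\log n}$, but only within $2^{O(\sqrt{\log n})}$ in general. The loss comes entirely from routing in expanders (Lemma~\ref{lem:meet}), where $2^{O(\sqrt{\log n})}$ is also the best bound we know of~\cite{GL}. It would also be interesting to find a deterministic version. Only the random shifts and Lemma~\ref{lem:agg} use randomness.

\appendix

\section{Solving the Bilinear Game}\label{app:game}

We run the proximal point method with Sherman's regularizer~\cite{Sh2}. Closely related solvers appear in~\cite{GKZ,EGP}.

\begin{proof}[Proof of Lemma~\ref{lem:game}]
Let $\theta:=1/20$ and $m_i(x):=|g_i|+\sum_j|A_{ij}|x_j$, and ignore rows with $m_i\equiv0$. For $x\in\mathcal X$ and $\|y\|_\infty\le1$, put
\[ \Phi(x,y):=\sum_jx_j(\ln x_j-1)+\theta\sum_im_i(x)y_i^2 . \]
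The Hessian of $x\ln x+\theta xy^2$ has a positive diagonal and determinant $2\theta-4\theta^2y^2>0$. Since $\sum_i|A_{ij}|\le1$, it follows that $\Phi$ is convex. So $V_z(z'):=\Phi(z')-\Phi(z)-\ip{\nabla\Phi(z),z'-z}$ is nonnegative.

From $z=(x,y)$ we move to the point $z'=(x',y')$ that satisfies
\begin{align*}
x'_j&=\min\Big\{M_j,\ x_j\exp\Big(-\theta(c+A^\top y')_j-\theta\sum_i|A_{ij}|(y_i'^{\,2}-y_i^2)\Big)\Big\},\\
y'_i&=\frac{2m_i(x)y_i+(Ax'-g)_i}{2m_i(x')}\quad\text{clipped to }[-1,1].
\end{align*}
In the $\ell_\infty$-norm, the first equation makes $\ln x'$ a $3\theta$-Lipschitz function of $y'$, with $\|\ln x'-\ln x\|_\infty\le3\theta$. On this range, the second makes $y'$ a $(1+e^{3\theta})$-Lipschitz function of $\ln x'$. Their composition contracts by a factor $1/2$. So $O(\log n)$ alternations give a pair that satisfies the first equation exactly and the second within $1/\poly(n)$. Relative precision $1/\poly(n)$ in each term of the sums suffices.

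Let $F(x,y):=(c+A^\top y,\ g-Ax)$. Coordinate by coordinate, the two equations say that
\[ \ip{\theta F(z')+\nabla\Phi(z')-\nabla\Phi(z),\ z^\circ-z'}\ge0 \]
for every feasible $z^\circ=(x^\circ,y^\circ)$, up to an error $1/\poly(n)$. Up to the same error,
\[ \theta\big(L(x',y^\circ)-L(x^\circ,y')\big)=\theta\ip{F(z'),z'-z^\circ}\le V_z(z^\circ)-V_{z'}(z^\circ)-V_z(z'). \]
Start from the point $z^0$ with $y=0$ and with $x$ uniform of norm $1$. Then $V_{z^0}(z^\circ)=O(\|x^\circ\|_1\log n+\|g\|_1+1)$. Sum over $T$ moves, and let $(\bar x,\bar y)$ be the average of the points reached. The choice $y^\circ=\mathrm{sign}(A\bar x-g)$ gives the claim.
\end{proof}

\section{Aggregating over a Layer}\label{app:agg}

We prove Lemma~\ref{lem:agg}. Every node of $P_c$ starts with a \emph{token} named $c$, and tokens of equal name are merged when they meet. All moves are recorded. Replaying them forwards and backwards aggregates values over the set of nodes that a token represents.

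We may assume $k=O(\log n)$. Put $\beta:=\lceil n^{1/k}\rceil$ and $\Delta:=8^k\beta\lceil C\log n\rceil$ for a large constant $C$. If the topology is known, put $\Delta:=1$ instead. We use the fact that packets on given paths of congestion and dilation at most $q$ can be delivered in $\tO(q)$ rounds by random delays~\cite{LMR}.

\subsection{Short Flows}

The next lemma is the method of~\cite{EGP}, with capacities added at the sinks. A \emph{slot} is a virtual vertex simulated by some node.

\begin{lemma}\label{lem:match}
Let at most $2n$ slots be colored red or blue. Suppose that $F$ disjoint red--blue pairs can be joined by paths of congestion and dilation at most $q$. In $\tO(q)$ rounds we can find a red--blue matching of expected size $\Omega(F/\log n)$, all of whose pairs can exchange a message in $\tO(q)$ rounds.
\end{lemma}

\begin{proof}
Assume $F\ge1$. Use one variable per arc of $G$, with cap $q$ and cost $1/(4q)$. Each red slot has a supply variable with cap $1$ and cost $-1$. Each blue slot has a sink variable with cap $1$ and cost $0$. Let $\mathrm{in}_v$ and $\mathrm{out}_v$ be the totals at node $v$, including supplies and sinks. Apply Lemma~\ref{lem:game} with $(Ax)_v=(\mathrm{in}_v-\mathrm{out}_v)/2$, with halved costs, and with $g=0$. The promised paths give an $x$ with $Ax=0$, norm at most $(q+2)F$, and cost at most $-3F/4$. So for $T=O(q\log n)$, the solution $\bar x$ satisfies
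\begin{equation}\label{eq:pseudo}
\text{total supply}-\sum_v|\mathrm{in}_v-\mathrm{out}_v|-\frac1{4q}\sum_{\text{arcs }a}\bar x_a\ \ge\ F/2 .
\end{equation}

Each red slot starts a packet with probability equal to its supply. At node $v$, a packet takes the outgoing arc or sink $j$ with probability $\bar x_j/\max\{\mathrm{in}_v,\mathrm{out}_v\}$, and otherwise it dies. It is discarded after $4q$ arcs. By induction on time, the expected number of uses of $j$ is at most $\bar x_j$. The two subtracted terms in~\eqref{eq:pseudo} therefore bound the expected numbers of dead and discarded packets. So at least $F/2$ packets reach a sink in expectation.

Start each packet at a uniformly random time in $\{1,\dots,q\}$. The packets are independent. The expected load is at most $1$ on each sink, and at most $1$ on each arc at each time. So w.h.p.\ all these loads are $O(\log n)$, and the walks take $\tO(q)$ rounds. Each blue slot keeps one of its packets.
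\end{proof}

\subsection{Merging Tokens in an Expander}

We will group the slots into \emph{bundles} of $\Delta$ slots, each bundle simulated by one node. Let $W$ be a graph of polylogarithmic degree on the slots, whose edges are paths in $G$ over which one round can be simulated in $\tO(q)$ rounds, where $q\ge D$. Suppose that every component of $W$ has conductance $1/\polylog(n)$.

A \emph{processor} is an intersection of a bundle and a component that has at least $\Delta/2$ slots. A slot is \emph{usable} if it lies in a processor and at least half of the slots of its component lie in processors. Each slot holds at most one token. The first part of the next proof adapts~\cite{GKS,GL}.

\begin{lemma}\label{lem:meet}
W.h.p., in $2^{O(k)}\tO(q)$ rounds, every component can merge all tokens of equal name in its usable slots. If the topology is known, $\tO(q)$ rounds suffice.
\end{lemma}

\begin{proof}
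\emph{Unknown topology.}
Consider a component that has usable slots. Its diameter is polylogarithmic, so it can number its processors consecutively. They form the interval of level $0$. Split each interval $I$ of level $i$ into $\min\{\beta,|I|\}$ nearly equal intervals of level $i+1$. A child $I'$ has relative size $\rho:=|I'|/|I|\ge1/(2\beta)$, and the intervals of level $k$ are singletons. Put $\Delta_i:=\Delta/8^i$. Then $\rho\Delta_i\ge(C/2)\log n$, which is what the Chernoff bounds below need.

At level $i$, we give each processor $\Delta_i$ \emph{channels} to independent uniform processors of its interval. For level $0$, every processor designates exactly $\Delta/2$ of its slots as ports. These make up at least a quarter of the component. Each port starts $O(1)$ lazy random walks with uniform stationary distribution. They mix within $1/\poly(n)$ in $\polylog(n)$ moves, with load $O(\log n)$ per slot and move. W.h.p.\ at least $\Delta$ walks of each processor end in ports, and it keeps the first $\Delta$. A round on all these channels takes $\tO(q)$ rounds of $G$.

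Given level $i$, w.h.p.\ each processor of $I$ has at least $\frac34\rho\Delta_i$ channels into each child $I'$, and is the head of at most $2\Delta_i$ channels. It pairs up its channels into $I'$. Each pair becomes a channel from the first head to the second. This gives at least $|I'|\Delta_i/4$ channels. Conditioned on the children that contain the heads, their ends are independent and uniform in $I'$. So w.h.p.\ each processor of $I'$ is the tail of at least $\Delta_{i+1}$ of them. It keeps $\Delta_{i+1}$, chosen without looking at their heads. A channel of level $i$ consists of $2^i$ channels of level $0$, and none is used twice within a level.

We now move the tokens down the levels. Before level $i$, all tokens of one name are in the same interval $I$, and each processor holds at most $8^i\Delta$ tokens, with distinct names. A fresh $O(\log n)$-wise independent hash function, broadcast over the BFS tree, maps each name to an element of $I$, and hence to a child. By~\cite{SSS}, w.h.p.\ a processor sends at most $2\rho\,8^i\Delta$ tokens to $I'$. It spreads them evenly over its channels into $I'$, at most $4\cdot64^i$ on each. So each processor receives at most $2\Delta_i\cdot4\cdot64^i=8^{i+1}\Delta$ tokens, and it merges equal names. Each level takes $2^{O(k)}\tO(q)$ rounds.

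\emph{Known topology.}
Now $\Delta=1$ and all slots are usable. Any permutation within the components can be routed in $W$ with polylogarithmic congestion and dilation~\cite{LR}, and hence in $G$ with congestion and dilation $\tO(q)$. By~\cite{GHZ}, for every graph and $h\ge D$, there is a distribution over paths of $\tO(h)$ hops for each pair of nodes, whose congestion on every demand is within $\tO(1)$ of the best congestion with $h$ hops. All nodes compute the same distributions. By Carath\'eodory's theorem we may take them to have polynomial support, so a packet can name its path. Thus any such permutation takes $\tO(q)$ rounds w.h.p., provided each sender knows the ID of its receiver.

Number the slots of a component in depth-first order of a BFS tree. Consecutive slots exchange IDs through the tree. By doubling, slot $i$ learns the IDs of all slots $i\pm2^j$. Odd--even merge sort~\cite{Bat} compares only such pairs, so it sorts the tokens by name with $O(\log^2n)$ permutations. Equal names are then consecutive, and they are merged by doubling.
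\end{proof}

\subsection{Aggregation Main Loop}

\begin{lemma}\label{lem:merge}
Let $q\ge D+\Delta$, and let $K$ tokens lie on distinct nodes. Suppose that at least $K/3$ disjoint pairs of equal name can be joined by paths of congestion and dilation at most $2q$. In the time of Lemma~\ref{lem:meet}, w.h.p.\ we can reduce the number of tokens by at least $K/7$.
\end{lemma}

\begin{proof}
First form bundles along the BFS tree. Each node packs the tokens it has or receives into bundles of $\Delta$, and passes on fewer than $\Delta$. The root fills its last bundle with empty slots. The routes are determined by subtree counts modulo $\Delta$, so this takes $\tO(D+\Delta)$ rounds. If $K\le\Delta$, all tokens have met. Otherwise there are at most $2K$ slots, and the promised pairs of slots are joined with congestion and dilation at most $4q$.

Let $W$ initially consist of a constant-degree expander on each bundle. Repeat the following $O(\log^2n)$ times, with $\eta:=c/\log n$ for a small constant $c$.
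\begin{enumerate}
\item Mark at most $\eta K$ edges of $W$, counted with multiplicity, so that each component of the unmarked graph has conductance $1/\polylog(n)$.
\item Apply Lemma~\ref{lem:meet} to these components, on copies of the tokens. If the count drops by at least $K/7$, keep the result and stop.
\item Color each component red or blue at random. Add the matching from Lemma~\ref{lem:match} to $W$.
\end{enumerate}
For step~1 we use the following theorem of~\cite{CS}. For any $\eta'>0$, in $\poly(1/\eta',\log n)$ rounds and w.h.p., one can remove at most an $\eta'$ fraction of the edges of a graph so that all components have conductance $1/\poly(1/\eta',\log n)$. Degrees and multiplicities in $W$ are $O(\log^2n)$, so $\eta'=1/\polylog(n)$ suffices. A round of $W$ takes $\tO(q)$ rounds of $G$.

By the expansion of the bundles, only $O(\eta K)$ slots lie outside processors, so only $O(\eta K)$ slots are unusable. Hence step~2 succeeds if at least $K/6$ promised pairs lie inside components. Otherwise at least $K/6$ pairs are split, and step~3 finds a matching of expected size $\Omega(K/\log n)$.

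We bound the number of such iterations by entropy, as in~\cite{KKOV}. Give each slot one unit of its own commodity. For each matching in turn, average the contents of the matched slots. Each slot then holds a probability distribution, and the sum of the entropies is at most $2K\ln(2n)$. Only marked edges move mass between components. So at most $\eta K$ mass lies outside the component where it started, and at most $4\eta K$ slots hold more than $1/4$ of such mass. Any other two slots in different components hold distributions at total variation distance at least $1/2$. By Pinsker's inequality, averaging them raises the sum of their entropies by at least $1/4$. Averaging never lowers this sum.

For small $c$, an unsuccessful iteration therefore raises the total entropy by $\Omega(K/\log n)$ in expectation. So the loop succeeds with probability at least $1/2$, and we restart it $O(\log n)$ times. Finally, each merged token returns to the starting node of one of its constituents.
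\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:agg}]
Call the set of nodes represented by a token a \emph{block}. A block in $P_c$ is \emph{open} if it has an edge to another block in $P_c$. Blocks can test this by replay. A block that is not open is a union of components of $G[P_c]$, and it takes no further part.

Every name has either no open block or at least two. Let $q\ge Q_{G,w}+\Delta$, and take a shortcut of quality at most $q$ for the sets $U_c$. Each graph $G[U_c]+E_c$ has a spanning tree of depth at most $q$, and each edge lies in at most $q+1$ of these trees. In a tree, all but at most one of any set of nodes can be paired by edge-disjoint paths. So the open tokens satisfy the hypothesis of Lemma~\ref{lem:merge}. After $O(\log n)$ applications, no block is open. The nodes check this over the BFS tree, and so they can find a sufficient $q$ by doubling.

By Definition~\ref{def:layer}, each cluster $C_c$ now lies in one block. The nodes of that block outside $C_c$ contribute a neutral value, and a replay computes the aggregate of $C_c$.
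\end{proof}

\end{document}
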